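# A Zelevinsky classification and a Mœglin–Waldspurger theorem for Hecke algebras of classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal H_n$ be the affine Hecke algebra of type $C_n$ with parameters $q,u_1,u_2$, over an algebraically closed field of characteristic different from $2$. Assuming only that $q\neq1$, we show that its simple modules are classified by the irreducible components of an explicit nilpotent variety. The classification computes all highest derivatives, including the self-dual ones, and it turns Aubert–Zelevinsky duality into a transposition. For $\mathrm{Sp}_{2n}(F)$ and $\mathrm{SO}_{2n+1}(F)$, this gives one description of the duality for all parities, and a classification of the Iwahori-spherical $\ell$-modular representations.

## 1. Introduction

**1.1.** Let $F$ be a non-Archimedean local field of characteristic $0$, with residue field of cardinality $q_F$. Zelevinsky [Z] classified the irreducible complex representations of $\mathrm{GL}_n(F)$ by multisegments. These also index the irreducible components of a variety of pairs $(x,y)$ of commuting operators of degrees $1$ and $-1$. Mœglin and Waldspurger [MW] proved that the Zelevinsky involution exchanges $x$ and $y$, and their algorithm is this exchange written in coordinates. The classification survives at roots of unity and in positive characteristic, if one uses a cyclic grading and imposes nilpotency [ArM, G2, Vi].

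**1.2.** Let $G_n$ be $\mathrm{Sp}_{2n}(F)$ or the split group $\mathrm{SO}_{2n+1}(F)$. Lanard and Mínguez [LM] found an algorithm for the Aubert–Zelevinsky duality [Au] of $G_n$ in terms of Langlands data, and they raised the problem of interpreting it geometrically. Their algorithm has three forms, for good, bad and ugly supercuspidals. Like the earlier one of Atobe and Mínguez [AM], it avoids derivatives with respect to self-dual supercuspidals, which were not understood.

Hazeltine and Lo [HL] have identified the bad case with the Pyasetskii involution. Antor and Okada [AO], following Evens and Mirković [EM], have given a microlocal description of the duality for unipotent representations. All these works use Langlands parameters and complex coefficients.

**1.3.** The representations of $G_n$ are governed by affine Hecke algebras $\mathcal H_n$ of type $C_n$ with three parameters [He]. Over $\mathbb C$, their simple modules are known in the following cases.

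- Kazhdan and Lusztig [KL, L3] treat equal or geometric parameters, away from roots of unity.
- S. Kato's exotic Deligne–Langlands correspondence [K] allows three parameters. It excludes roots of unity of small order and certain relations among the parameters.
- Varagnolo and Vasserot [VV], proving a conjecture of Enomoto and Kashiwara [EK], allow roots of unity. They exclude the weights $\pm1$, which correspond to self-dual supercuspidals.
- For equal or geometric parameters at roots of unity, there are descriptions by perverse sheaves [G1, Va, Li].

Miemietz [Mi] has partial results by algebraic methods, again with restrictions on the weights. To our knowledge, no classification valid for all parameters was known, even over $\mathbb C$.

**1.4.** We give such a classification, over any algebraically closed field $k$ of characteristic different from $2$ and for $q\ne1$. A central character of $\mathcal H_n$ determines a complex symplectic space $V$ of dimension $2n$, graded by $k^\times$. Let $\Lambda(V)$ be the variety of nilpotent solutions of
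$$[x,y]+\sum_{j=1,2}\big(v_j\langle w_j,\cdot\rangle+w_j\langle v_j,\cdot\rangle\big)=0. \tag{1}$$
Here $x,y$ are self-adjoint operators of degrees $q,q^{-1}$, and $v_j,w_j$ are vectors of degrees $u_j,u_j^{-1}$. Our main result, Theorem 3.2, says the following.

- The simple modules with this central character correspond bijectively to the irreducible components of $\Lambda(V)$.
- Highest derivatives, self-dual or not, are obtained by removing an isotropic part of the socle of a general point.
- Aubert–Zelevinsky duality exchanges $(x,v)$ with $(y,w)$.

No local systems or signs appear. The characteristic of $k$ matters only through the multiplicative relations among the parameters and the weights.

In Section 10 we deduce a Mœglin–Waldspurger theorem for $G_n$, which does not depend on the endoscopic classification. We also describe $\rho\rtimes\pi$ for self-dual $\rho$ and arbitrary irreducible $\pi$, and we classify the Iwahori-spherical representations modulo $\ell$.

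**1.5.** Here is an example. Let $\rho$ be self-dual and suppose that $\rho\rtimes\sigma$ is reducible, with $\sigma$ supercuspidal. For the constituents of $\rho|\cdot|\times\rho\rtimes\sigma$, the spaces $V_{q^{-1}},V_1,V_q$ have dimensions $1,2,1$. The pair $(x,v_1)$ amounts to two vectors in the plane $V_1$.

There are five components, according as these vectors are both zero, only the first is zero, only the second is zero, they are non-zero and proportional, or they are independent. So there are five constituents. The duality exchanges the first with the fifth and the second with the third, and it fixes the fourth.

**1.6.** The proof has three ingredients.

- We determine the endomorphism algebra that controls self-dual derivatives. It has one or two simple modules, and these match the components of a cone of isotropic maps.
- We show that the cocenter of $\mathcal H_n$ forces generic parameters to detect all projective modules. This replaces the finiteness of orbits used in [KL, K], which fails for special parameters. Geck and Rouquier [GR] used the center of a finite Hecke algebra in a similar way.
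- We compare simple modules with components through characteristic cycles. This follows Lusztig [L2] and Kashiwara–Saito [KSa], with a triangularity argument in the spirit of [BK].

The space of pairs $(x,v)$, and its relation with $\mathcal H_n$, are due to S. Kato [K].

**1.7.** We do not treat characteristic $2$ or $q=1$. Modulo $\ell$, we state results on $G_n$ only for Iwahori-spherical representations, since other supercuspidal supports require an identification of the Hecke algebra. We list the components by multisegments in one family of cases (Proposition 10.4); in general they are constructed recursively (Proposition 5.1). We give no closed formula for the Langlands data of a component.

**1.8.** Section 2 fixes notation, and Section 3 states the main theorem. Sections 4 and 5 study derivatives of modules and of components. Sections 6 and 7 contain the triangularity criterion and the deformation argument. The theorem is proved in characteristic zero in Section 8 and in positive characteristic in Section 9. Section 10 contains the applications.

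## 2. Preliminaries

Throughout, $k$ is algebraically closed of characteristic different from $2$, and $q,u_1,u_2\in k^\times$ with $q\neq1$.

**2.1. The Hecke algebra.** The group $W_n$ of signed permutations acts on $k(X_1,\dots,X_n)$. For $j<n$ the reflection $s_j$ exchanges $X_j$ and $X_{j+1}$, and $s_n$ inverts $X_n$. Set
$$c_j=\frac{X_j-qX_{j+1}}{X_j-X_{j+1}}\quad(j<n),\qquad c_n=\frac{(X_n-u_1)(X_n-u_2)}{X_n^2-1},\qquad \tau_j=c_j(1-s_j).$$
Let $\mathcal H_n$ be the subalgebra of $k(X)\rtimes W_n$ generated by the $X_j^{\pm1}$ and the $\tau_j$. The same definition makes sense over any domain.

Put $q_j=q$ for $0<j<n$, $q_n=-u_1u_2$, $q_0=-u_1/u_2$, and $T_j=q_j-\tau_j$. Then $\mathcal H_n$ is the Iwahori–Hecke algebra of the Coxeter group $\widetilde C_n$, with parameters $q_0,q,q_n$, in its Bernstein presentation [L1]. It is free over $k[X^{\pm1}]$ with basis $(T_w)_{w\in W_n}$, and its center is $k[X^{\pm1}]^{W_n}$.

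The Iwahori–Matsumoto involution sends $X_j$ to $X_j^{-1}$ and $T_j$ to $-q_jT_j^{-1}$. We write $\widehat L$ for the twist of a module $L$ by it. Since $-1\in W_n$, Theorem 2 of [Ka] gives
$$[\widehat L]=\sum_{J\subset\{1,\dots,n\}}(-1)^{|J|}\,[\mathrm{Ind}_J\mathrm{Res}_JL], \tag{2}$$
so this is the Aubert–Zelevinsky duality of $\mathcal H_n$.

**2.2. Weights.** A *weight* of a finite-dimensional module $L$ is a simultaneous eigenvalue $\nu\in(k^\times)^n$ of $X_1,\dots,X_n$. A central character is a $W_n$-orbit of weights. We attach to it a complex symplectic space $V=\bigoplus_{i\in k^\times}V_i$, with $V_i$ dual to $V_{i^{-1}}$ and
$$\dim V_i=\#\{j:\nu_j=i\}+\#\{j:\nu_j^{-1}=i\}.$$
Let $\mathrm{Irr}_k(V)$ be the set of simple modules with this central character.

Let $\Delta_i^rL$ be the generalized eigenspace of $X_1,\dots,X_r$ for the eigenvalue $i$. It is a module over $\mathcal H_{n-r}$, acting through the last $n-r$ variables. Let $\varepsilon_i(L)$ be the largest $r$ with $\Delta_i^rL\ne0$.

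**2.3. Three integers.** Let $i\in k^\times$, let $r\ge1$, and let $V'$ be a graded symplectic space. If $i^2\neq1$, put $\kappa=1$ and $b=0$. If $i^2=1$, put
$$f=\#\{j:u_j=i\}+\dim V'_{qi}-\dim V'_i,\qquad b=\max(0,r-f),$$
and let $\kappa=2$ if $r\ge f\ge1$ and $\kappa=1$ otherwise. In both cases put $d=2^b\,r!$.

## 3. The nilpotent variety and the main theorem

**3.1.** Let $G$ be the group of graded isometries of $V$. It is a product of general linear and symplectic groups, so it is connected.

Let $E=E(V)$ be the space of triples $(x,v_1,v_2)$, where $x$ is self-adjoint of degree $q$ and $v_j\in V_{u_j}$. Its dual is the space of triples $(y,w_1,w_2)$, where $y$ is self-adjoint of degree $q^{-1}$ and $w_j\in V_{u_j^{-1}}$. With a suitable normalization of the pairing, (1) is the vanishing of the moment map on $T^*E$.

A point $M=(x,y,v,w)$ is *nilpotent* if there is a complete flag of graded isotropic subspaces $V^1\subset\dots\subset V^n$, stable under $x$ and $y$, with all $v_j,w_j$ in $V^n$. Let $\Lambda(V)$ be the closed set of nilpotent solutions of (1), and let $\mathrm{Comp}(V)$ be its set of irreducible components.

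The *socle* of $M$ in degree $i$ is
$$\mathrm{soc}_iM=\{a\in V_i:\ xa=ya=0,\ \langle v_j,a\rangle=\langle w_j,a\rangle=0\ \text{ for } j=1,2\}.$$
Let $\varepsilon_i(M)$ be the maximal dimension of an isotropic subspace $U\subset\mathrm{soc}_iM$. Each such $U$ gives a point $M'$ on $V'=U^\perp/U$. For $Z\in\mathrm{Comp}(V)$, let $\varepsilon_i(Z)$ be the value of $\varepsilon_i$ at a general point $M$ of $Z$. We show in Section 5 that the corresponding $M'$ is a general point of a component $D_iZ$.

Finally, let $V^t$ be $V$ with the grading inverted. It is isomorphic to $V$. The map $(x,y,v,w)\mapsto(-y,x,w,v)$ sends $\Lambda(V)$ to $\Lambda(V^t)$, and it induces an involution $Z\mapsto Z^t$ of $\mathrm{Comp}(V)$.

**3.2. Theorem.** *There are bijections $\mathrm{Comp}(V)\to\mathrm{Irr}_k(V)$, $Z\mapsto L(Z)$, with the following properties.*

1. *For every $i\in k^\times$ we have $\varepsilon_i(L(Z))=\varepsilon_i(Z)$. If this number is $r\ge1$, then $\Delta_i^rL(Z)\simeq L(D_iZ)^{\oplus d}$, where $d$ is attached to $(i,r,V')$ as in 2.3.*
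2. *$\widehat{L(Z)}\simeq L(Z^t)$.*
3. *Suppose that $k$ has positive characteristic, and lift the parameters and the central character to their Teichmüller representatives. Then the decomposition matrix is square and unitriangular, and $L(Z)$ occurs once in the reduction of the module labelled by $Z$ in characteristic zero.*

## 4. Derivatives of simple modules

In this section we fix $i\in k^\times$, $r\ge1$, and $L'\in\mathrm{Irr}_k(V')$ with $\varepsilon_i(L')=0$. Let $\dim V'=2m$ and $n=r+m$, and write $\Delta=\Delta_i^r$.

**4.1. Proposition.** *If $i^2=1$, then $f\geq0$. There are exactly $\kappa$ simple $\mathcal H_n$-modules $L$ such that $L'$ embeds in $\Delta L$. Each of them satisfies $\varepsilon_i(L)=r$ and $\Delta L\simeq L'^{\oplus d}$.*

If $L$ is simple and $\varepsilon_i(L)=r$, then every simple submodule of $\Delta L$ has $\varepsilon_i=0$. So the proposition shows that $\Delta L$ is isotypic, and we write $D_iL$ for its simple constituent.

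For complex representations of $G_n$, the isotypic property is due to Jantzen [J]. The case $i^2\neq1$ is the usual argument of [G2, Mi]. What is new is the value of $\kappa$ and $d$ when $i^2=1$.

**4.2.** Put $z_j=(X_j-i)/(X_j+i)$ and $O=k[[z_1,\dots,z_r]]$. Define
$$P=\mathcal H_n\otimes_{k[X_1^{\pm1},\dots,X_r^{\pm1}]\otimes\mathcal H_m}(O\otimes L').$$
This is a free $O$-module of finite rank. Let $\Delta P$ be the summand on which $X_1-i,\dots,X_r-i$ are topologically nilpotent. Let $W'=S_r$ if $i^2\ne1$, and $W'=W_r$ if $i^2=1$, acting on the first $r$ variables.

The module $P$ is filtered by pieces $T_w\otimes(O\otimes L')$, with $w$ minimal in $wW_m$. The weights of such a piece are obtained from a weight $\mu$ of $L'$ by inserting $r$ entries equal to $i^{\pm1}$, without changing the order of the entries of $\mu$. Since $\mu_1\ne i$, no weight starts with $r+1$ entries equal to $i$. For the same reason, $\Delta P$ is filtered by the pieces with $w\in W'$.

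Let $\partial_j=(z_j-z_{j+1})^{-1}(1-s_j)$ for $j<r$. If $i^2=1$, let $\iota\in W_r$ invert $X_r$, so that $\iota z_r=-z_r\iota$, and put
$$K=z_r^{f-1}(1-\iota).$$
Let $R$ be the subalgebra of $\mathrm{Frac}(O)\rtimes W'$ generated by $O$, the $\partial_j$ and, if $i^2=1$, the element $K$.

**4.3. Lemma.** *If $i^2=1$, then $f\ge0$. The algebra $R$ acts on $P$ on the right, commuting with $\mathcal H_n$. It is free over $O$ on products of generators indexed by $W'$, and the action gives an isomorphism $R\otimes L'\simeq\Delta P$.*

*Proof.* Right multiplication by $\tau_j$, $j<r$, preserves $P$. As $q\neq1$, the element $\tau_j$ is a unit multiple of $\partial_j$.

Suppose that $i^2=1$. The element $\iota$ commutes with $\mathcal H_m$, and the leading term of $T_\iota$ is $c\iota$, where
$$c=\frac{(X_r-u_1)(X_r-u_2)}{X_r^2-1}\prod_{j>r}\frac{(X_r-qX_j)(X_r-qX_j^{-1})}{(X_r-X_j)(X_r-X_j^{-1})}.$$
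The numerator and the denominator of $c$ commute with $\mathcal H_m$, and they act on $O\otimes L'$ by non-zero elements of $k[[z_r]]$. Counting zeros, we see that $c$ acts by a unit times $z_r^{f-1}$.

The product of the numerator with $\iota$ lies in $\mathcal H_n$, since up to a monomial it is the product of the usual intertwining elements along a reduced word for $\iota$. Hence $W_r$ acts on $P\otimes_O\mathrm{Frac}(O)$ by right multiplication.

Put $J=c\iota$. To study its poles we may assume $r=1$, by induction in stages. Write $z=z_1$, and let $\zeta\in O$ be the image of $X_1$. We have an exact sequence
$$0\to O\otimes L'\to\Delta P\to T_\iota\otimes(O\otimes L')\to0,$$
in which $X_1$ acts by $\zeta$ on the submodule and by $\zeta^{-1}$ on the quotient. For $a\in L'$, let $\tilde a\in\Delta P$ lift $T_\iota\otimes a$. Then
$$(1\otimes a)J=(\zeta^{-1}-\zeta)^{-1}(X_1-\zeta)\,\tilde a,$$
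because both sides are $\zeta^{-1}$-eigenvectors with the same image in the quotient.

Now $\zeta^{-1}-\zeta$ is a unit times $z$, so $zJ$ preserves $P$. Modulo $z$ it preserves $1\otimes L'$, and therefore it acts on $P/zP$ by a scalar, by Schur's lemma. Its square is a unit times $z^{2f}$. Thus $f\ge0$, and the scalar vanishes exactly when $f\ge1$.

If $f\geq1$, it follows that $J$ preserves $P$, and so does $K$. If $f=0$, then $\iota$ preserves $P$ and is congruent to $\pm1$ modulo $z$. After replacing the action of $\iota$ by its negative if necessary, $K$ again preserves $P$.

In all cases, each generator sends $1\otimes a$ to a unit times $T_s\otimes a$ plus lower terms, where $s$ is the corresponding generator of $W'$. Lengths in $W_n$ add along reduced words of $W'$. So the product of generators along a reduced word for $w\in W'$ has leading term a unit times $T_w$. By 4.2, these products form an $O$-basis of $\mathrm{Hom}_{\mathcal H_m}(L',\Delta P)$, and $\Delta P$ is $L'$-isotypic. Since $R$ embeds in this space, the lemma follows. ∎

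**4.4. Lemma.** *The algebra $R$ has exactly $\kappa$ simple modules, each of dimension $d$.*

*Proof.* The algebra $R$ is the completion of a graded algebra, with $\deg z_j=1$, $\deg\partial_j=-1$ and $\deg K=f-1$. So its simple modules are graded.

The $z_j$ and $\partial_j$ generate the nil-Hecke algebra, which is a matrix algebra of size $r!$ over the ring $\mathrm{Sym}$ of symmetric polynomials. Its unique graded simple module is the coinvariant algebra $C_r$. This settles the case $i^2\ne1$.

Suppose that $i^2=1$, and write $R_r$ for $R$. If $f\ge1$, then $\iota\mapsto-\iota$ defines an automorphism $\omega$ of $R_r$.

*The case $r\le f$.* The operator $K$ maps $k[z]$ into $z_r^fk[z]$, and $z_r^r=0$ in $C_r$. So $C_r$ is a simple $R_r$-module on which $K=0$. If $r=f$, then $K$ acts on its twist by $\omega$ as $2z_r^{r-1}\neq0$, and we get two simple modules $C_f^{\pm}$.

There are no others. Every simple module is a quotient of the module induced from $C_r$, whose Poincaré polynomial is that of $C_r$ multiplied by $\prod_{j=0}^{r-1}(1+T^{f-1-j})$. Its part of lowest degree has dimension $1$ if $r<f$ and dimension $2$ if $r=f$. This part has non-zero image in each simple quotient.

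*The case $r>f$.* Every simple module is a quotient of one of the modules $N_\pm$ induced from $C_b\otimes C_f^\pm$. They have dimension $2^br!$ and are exchanged by $\omega$. For $f=0$ there is only one of them.

The natural module $k[z]$ has a unique graded simple quotient $S$. We claim that $\dim S\geq2^br!$.

Let $A\subset k[z]$ be the ring of polynomials symmetric in the last $f$ variables. Let $\mathrm{res}:A\to k[z_1,\dots,z_b]$ set these variables to zero. Let $\gamma\in S_r$ move $z_b$ to the last position, and consider
$$D=\partial_b\cdots\partial_{r-1}K\gamma\in R_r.$$
For $g\in A$ we have $K\gamma g=z_r^fh$, where $h=z_r^{-1}(1-\iota)\gamma g$ is symmetric in $z_b,\dots,z_{r-1}$. Write $h=\sum_jh_jz_r^j$, with $h_j$ symmetric in $z_b,\dots,z_r$.

The operator $\partial_b\cdots\partial_{r-1}$ sends $z_r^{f+j}$ to $(-1)^f$ times the complete symmetric polynomial of degree $j$ in $z_b,\dots,z_r$. Hence $Dg\in A$, and
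$$\mathrm{res}(Dg)=(-1)^f\,z_b^{-1}(1-\iota_b)\,\mathrm{res}(g),$$
where $\iota_b$ changes the sign of $z_b$. So $D$, the $z_j$ with $j\le b$, and the $\partial_j$ with $j<b$ induce the generators of the nil-Hecke algebra of type $C_b$ on $k[z_1,\dots,z_b]$.

As $2$ is invertible, the coinvariant algebra of $W_b$ is simple over that algebra. Therefore, if $g\in A$ maps to zero in $S$, then $\mathrm{res}(g)$ is zero in this coinvariant algebra. The image of $\mathrm{Sym}$ in the coinvariant algebra has dimension $2^b$. So its image in $S$ has dimension at least $2^b$, and the claim follows from the matrix algebra structure.

Consequently $S$ is one of the $N_\pm$, and both are simple. It remains to distinguish them when $f\ge1$. The element $\partial_{b+1}\cdots\partial_{r-1}z_r^{f-1}\iota$ has degree $0$, acts by $\pm1$ on the line of lowest degree in $S$, and is negated by $\omega$. So $S$ is not isomorphic to its twist by $\omega$. ∎

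*Proof of Proposition 4.1.* For a simple $R$-module $S$, the module $N=P\otimes_RS$ has $\Delta N=S\otimes L'$, and it is generated by $\Delta N$. If $N_1\subsetneq N$ is a submodule, then $\mathrm{Hom}_{\mathcal H_m}(L',\Delta N_1)=\mathrm{Hom}(P,N_1)$ is a proper $R$-submodule of $S$. So $\Delta N_1=0$.

Thus $N$ has a unique simple quotient $L_S$, and $\Delta L_S=S\otimes L'$. In particular $\mathrm{Hom}(P,L_S)=S$, so $L_S$ determines $S$. Conversely, if $L$ is simple and $L'\hookrightarrow\Delta L$, then $\mathrm{Hom}(P,L)$ contains a simple module $S$, and $L=L_S$. We conclude by 4.2 and Lemma 4.4. ∎

## 5. Derivatives of components

For $r\geq1$, let $\mathcal I$ be the scheme of pairs $(U,M)$ such that $M$ solves (1) and $U\subset\mathrm{soc}_iM$ is isotropic of dimension $r$. The point $M$ is nilpotent if and only if $M'$ is. In one direction we lift a flag, and in the other we take the images of the $V^j\cap U^\perp$. Since $q\neq1$, the subspace $U$ is maximal if and only if $\mathrm{soc}_iM'=0$.

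**5.1. Proposition.** *The variety $\Lambda(V)$ has pure dimension $\dim E$. The map $D_i$ is well defined, and it is $\kappa$-to-one from the components with $\varepsilon_i=r$ onto the components of $\Lambda(V')$ with $\varepsilon_i=0$.*

*Let $M$ be general in a component $Z$ with $\varepsilon_i(Z)=r$. Then the possible $U$ form the Lagrangian Grassmannian of $\mathbb C^{2b}$, and they are permuted transitively by the stabilizer of $M$. The scheme-theoretic preimage of $D_iZ$ in $\mathcal I$ is smooth at these points $(U,M)$.*

*Proof.* We use induction on $\dim V$. Write $V=U\oplus V'\oplus U^*$, and fix $M'\in\Lambda(V')$ with $\mathrm{soc}_iM'=0$. Consider the complex
$$V'_{i^{-1}}\xrightarrow{\ \alpha\ }N\xrightarrow{\ \beta\ }V'_{i^{-1}},\qquad N=V'_{qi^{-1}}\oplus V'_{q^{-1}i^{-1}}\oplus\mathbb C^{\{j:\,u_j=i\}}\oplus\mathbb C^{\{j:\,u_j^{-1}=i\}}.$$
Here $\alpha(a)=(xa,ya,\langle v_j,a\rangle,\langle w_j,a\rangle)$, and $\beta\alpha$ is the left side of (1). The cokernel of $\beta$ is dual to $\mathrm{soc}_iM'$, so $\beta$ is surjective.

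A point $M$ over $M'$ is given by a linear map $\varphi:U^*\to N$, together with the components $U^*\to U$ of $x$ and $y$ when their degrees allow them. These last components do not enter (1). The $(U^*,V')$-block of (1) reads $\beta\varphi=0$.

If $i^2\neq1$, there is no other equation, and the solutions form a vector bundle over the set of $M'$.

Suppose that $i^2=1$. Then $N$ carries a non-degenerate symmetric form, for which $\beta$ is adjoint to $\alpha$. The quadratic space $H=\ker\beta/\mathrm{im}\,\alpha$ has dimension $2f$. The $(U^*,U)$-block of (1) says that the induced map $\bar\varphi:U^*\to H$ has isotropic image.

This cone of maps is irreducible if $r<f$ or $f=0$. Otherwise it has two components, one for each family of maximal isotropic subspaces. A general $\bar\varphi$ has rank $\min(r,f)$. Differentiating the equations shows that the cone is smooth, as a scheme, at such a point, and that its dimension there is
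$$2rf-\tfrac12r(r+1)+\tfrac12b(b+1).$$
When $\kappa=2$, the subspace $\mathrm{im}\,\alpha+\mathrm{im}\,\varphi$ is maximal isotropic in the fixed space $N$. So the two families are not exchanged when $M'$ varies.

In all cases, the number of equations equals the dimension of the Grassmannian of subspaces $U$, and the number of unknowns is $\dim E(V)-\dim E(V')$. Hence the preimage in $\mathcal I$ of a component $Z'$ with $\varepsilon_i(Z')=0$ has $\kappa$ components. They are generically smooth of dimension $\dim E+\frac12b(b+1)$.

If $i^2\ne1$, then $\mathrm{soc}_iM=U$. If $i^2=1$, then $\mathrm{soc}_iM\simeq U\oplus\ker\bar\varphi$, and for general $\varphi$ the symplectic form has rank $2b$ on it. A non-degenerate subspace of dimension $2b$ in the socle splits off from $M$. So $\mathrm{Sp}_{2b}$ fixes $M$, and it permutes transitively the maximal isotropic subspaces of the socle.

The general fibres of the projection to $\Lambda(V)$ are therefore Lagrangian Grassmannians, irreducible of dimension $\frac12b(b+1)$. So distinct components upstairs have distinct images, each of dimension $\dim E$. Finally, if $V\ne0$, every point of $\Lambda(V)$ has $\varepsilon_i>0$ for some $i$. This gives the purity of $\Lambda(V)$ and the remaining assertions. ∎

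## 6. A triangularity criterion

Call a *system* a family of finite sets $\mathcal A_V$, with functions $\varepsilon_i$ and maps $D_i$, such that:

- $\mathcal A_0$ is a point;
- for $V\neq0$, every element of $\mathcal A_V$ has some $\varepsilon_i>0$;
- $D_i$ is $\kappa$-to-one from the elements with $\varepsilon_i=r\ge1$ onto the elements of $\mathcal A_{V'}$ with $\varepsilon_i=0$.

By Propositions 4.1 and 5.1, the sets $\mathrm{Irr}_k(V)$ and $\mathrm{Comp}(V)$ form systems.

**6.1. Lemma.** *Let $\mathcal A$ and $\mathcal B$ be systems. Let $m:\mathcal A_V\times\mathcal B_V\to\mathbb N$ be matrices, equal to $1$ for $V=0$, with the following properties.*

(a) *The rows $m(A,\cdot)$ are linearly independent.*

(b) *If $m(A,B)\ne0$, then $\varepsilon_i(A)\le\varepsilon_i(B)$ for all $i$.*

(c) *If $\varepsilon_i(B)=r\ge1$ and $\varepsilon_i(A')=0$, then*
$$\sum_{\varepsilon_i(A)=r,\ D_iA=A'}m(A,B)=m(A',D_iB).$$

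*Then there is a unique bijection $\theta:\mathcal A_V\to\mathcal B_V$ with $m(A,\theta A)\neq0$ for all $A$. It preserves the $\varepsilon_i$ and commutes with the $D_i$, and it makes $m$ unitriangular for a suitable order.*

*Proof.* We use induction on $\dim V$. For each $i$ and each $r\ge1$, the two sets have the same number of elements with $\varepsilon_i=r$.

By (a) and (b), the rows with $\varepsilon_i\ge1$ span all vectors supported on the columns with $\varepsilon_i\ge1$. Every column has $\varepsilon_i\geq1$ for some $i$. So $m$ is square and invertible, and there is a bijection $\theta$ with non-zero entries. By (b) and the equality of cardinalities, any such $\theta$ preserves each $\varepsilon_i$.

Consider the diagonal block $\varepsilon_i=r\geq1$, which is invertible. By (c) and induction, it is block triangular, with diagonal blocks of size $\kappa$ whose columns have sum $1$. These small blocks are invertible with entries in $\mathbb N$, so they are permutation matrices.

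Hence $\theta$ is uniquely determined on the block $\varepsilon_i=r$, where it commutes with $D_i$ and has entries $1$. These blocks cover $\mathcal A_V$, so $\theta$ is unique. Finally, a square matrix with a unique permutation of non-zero entries is triangular after reordering. ∎

## 7. Generic parameters

Let $\mathcal O=k$ in characteristic zero, and let $\mathcal O$ be the ring of Witt vectors of $k$ otherwise. Write $[a]\in\mathcal O$ for the Teichmüller representative of $a\in k$. Put
$$A=\mathcal O[[t_0,t_1,t_2]],\qquad \mathbf q=[q](1+t_0),\qquad \mathbf u_j=[u_j](1+t_j).$$
In characteristic zero we use $e^{t_j}$ in place of $1+t_j$.

Let $\mathcal H_A$ be the Hecke algebra over $A$ with these parameters. Let $\mathcal Z$ be the completion of its center at the central character $V$, and let $\widetilde{\mathcal H}$ be the corresponding completion of $\mathcal H_A$.

The group $K_0$ of projective $\widetilde{\mathcal H}$-modules has a basis given by primitive idempotents $e_L$, for $L\in\mathrm{Irr}_k(V)$. For $c=\sum n_Le_L$ and a module $N$ over a field, put $\mathrm{rk}_cN=\sum n_L\dim e_LN$.

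We use the following theorem of He–Nie [HN] and Ciubotaru–He [CH].

> *The cocenter of an affine Hecke algebra with independent indeterminate parameters is a free module over the ring of Laurent polynomials in the square roots of the parameters.*

The required square roots exist in $A$. So $\mathcal H_A/[\mathcal H_A,\mathcal H_A]$ is free over $A$.

**7.1. Proposition.** *Let $0\neq c\in K_0$. There are a prime ideal $\mathfrak p$ of $\mathcal Z$ with $\mathfrak p\cap A=0$, and a simple $\widetilde{\mathcal H}$-module $N$ over the algebraic closure $\Omega$ of $\mathrm{Frac}(\mathcal Z/\mathfrak p)$, such that $\mathrm{rk}_cN\neq0$.*

*Proof.* We may assume that some $n_L$ is non-zero in $k$. Then the image $\bar c$ of $\sum n_Le_L$ in the cocenter $C$ of $\widetilde{\mathcal H}$ is non-zero, because its trace on $L$ is $n_L$.

The $\mathcal Z$-module $C$ is finitely generated. It is obtained from the cocenter of $\mathcal H_A$ by a flat base change, so it has no $A$-torsion. Let $\mathfrak p$ be a minimal prime in the support of $\bar c$. It is an associated prime of $C$, and hence $\mathfrak p\cap A=0$.

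The element $\bar c$ remains non-zero in the completion of $C$ at $\mathfrak p$. So $c$ is non-zero in the group $K_0$ of the completion of $\widetilde{\mathcal H}$ at $\mathfrak p$. That algebra is finite over a complete local ring, so its $K_0$ is detected by the ranks on simple modules. ∎

## 8. Proof in characteristic zero

By extension of scalars from a countable algebraically closed subfield, we may assume that $k=\mathbb C$.

**8.1. The convolution algebra.** For a weight $\nu$ with central character $V$, let $\widetilde E_\nu$ be the variety of pairs consisting of:

- a graded isotropic flag $V^\bullet$, with $V^j/V^{j-1}$ of degree $\nu_j$;
- a point $(x,v)\in E$ such that $x$ preserves the flag and $v_1,v_2\in V^n$.

It is a vector bundle over a flag variety of $G$. Let $\mathbf L_\nu$ be the direct image of the constant sheaf on $E$, and let $\mathbf L=\bigoplus_\nu\mathbf L_\nu$. The group $\mathbf G=G\times(\mathbb C^\times)^3$ acts, the last factors scaling $x,v_1,v_2$.

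We recall the standard description of $\mathcal R=\mathrm{Ext}^*_{\mathbf G}(\mathbf L,\mathbf L)$; see [Sa], and compare [K, VV]. It lies in even degrees, and it acts faithfully on
$$\bigoplus_\nu H^*_{\mathbf G}(\widetilde E_\nu)=\bigoplus_\nu\mathbb C[z_1,\dots,z_n,t_0,t_1,t_2].$$
It is generated by the projectors, the polynomials, and one operator with target $\nu$ for each $\nu$ and each simple reflection $s$. This operator is $Q\alpha_s^{-1}(1-s)$ if $s\nu=\nu$, where $\alpha_s$ is the simple root, and it is $Qs$ otherwise. For $s=s_j$ with $j<n$, we have $Q=z_j-z_{j+1}-t_0$ if $\nu_j=q\nu_{j+1}$, and $Q=1$ if not. For $s=s_n$, we have $Q=\prod_{u_j=\nu_n}(z_n-t_j)$.

Substitute $X_j=\nu_je^{z_j}$ in 2.1. Each factor of each $c_j$ becomes a unit, or a unit times one of these linear forms. So the completion of $\mathcal R$ and $\widetilde{\mathcal H}$ are the same algebra of operators.

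By the decomposition theorem, the simple summands of $\mathbf L$, up to shift, are the complexes $\mathcal P_L=e_L\mathbf L$ for $L\in\mathrm{Irr}_k(V)$. Here $e_L$ is chosen homogeneous. The complex $\mathcal P_L$ occurs in $\mathbf L_\nu$ exactly when $\nu$ is a weight of $L$.

The singular support of $\mathbf L_\nu$ consists of solutions of (1) that are nilpotent for a flag of type $\nu$. So it is a union of components of $\Lambda(V)$. Let $m(L,Z)$ be the multiplicity of $Z$ in the characteristic cycle of the simple perverse sheaf underlying $\mathcal P_L$.

We check the hypotheses of Lemma 6.1. Condition (b) holds, because $\mathcal P_L$ occurs in some $\mathbf L_\nu$ with $\nu$ starting with $\varepsilon_i(L)$ entries equal to $i$.

**8.2. Lemma.** *The rows of $m$ are linearly independent.*

*Proof.* By Kashiwara's index theorem [KS, §9.7], a relation among the rows gives a non-zero $c=\sum n_Le_L$ such that
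$$\sum_Ln_L\,\chi\big((\mathcal P_L)_p\big)=0\qquad\text{for all }p\in E.$$
Take $\mathfrak p$ and $\Omega$ as in Proposition 7.1. They give a semisimple element $\xi\in\mathrm{Lie}(\mathbf G)\otimes\Omega$ whose coordinates $t_0,t_1,t_2$ are linearly independent over $\mathbb Q$. We may assume that $\xi$ lies in the Lie algebra of a complex torus $S\subset\mathbf G$, which we take minimal.

By the localization theorem [CG, Ch. 8; L3], the specialization of $\mathcal R$ at $\xi$ is $\mathrm{Ext}^*(\mathbf L^S,\mathbf L^S)\otimes\Omega$. Here $\mathbf L^S$ is the direct image on $E^S$ of the constant sheaf on $\bigsqcup_\nu\widetilde E_\nu^S$. The simple modules are the multiplicity spaces of the simple summands of $\mathbf L^S$.

The space $E^S$ is the space $E$ for a finer grading, in which the three parameters are independent. So we are in the generic case of [K]: the centralizer $G^S$ has finitely many orbits on $E^S$, with connected stabilizers. Indeed, the problem splits along the $\mathbf q$-lines of degrees. On a pair of distinct dual lines, one classifies a representation of a linear quiver with at most one marked vector. On a self-dual line there is no vector, and the reductive part of a stabilizer is a product of general linear and symplectic groups.

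It follows that the simple summands of $\mathbf L^S$ have distinct supports, and so their Euler characteristic functions are linearly independent. Therefore the virtual modules
$$N_p=H^{\rm even}(\mathbf L^S_p)-H^{\rm odd}(\mathbf L^S_p),\qquad p\in E^S,$$
span the rational Grothendieck group at $\xi$.

By localization again, $N_p$ is the specialization at $\xi$ of $H^*_S(\mathbf L_p)$. So the rank of $e_L$ on $N_p$ is the generic rank of $H_S^*((\mathcal P_L)_p)$, counted with signs, which is $\chi((\mathcal P_L)_p)$. Hence $\mathrm{rk}_c$ vanishes on all $N_p$. This contradicts Proposition 7.1. ∎

**8.3. Lemma.** *The matrix $m$ satisfies condition* (c).

*Proof.* Let $\varepsilon_i(Z)=r$ and $\varepsilon_i(L')=0$. Let $Y$ be the variety of pairs $(U_\bullet,(x,v))$, where $U_\bullet$ is a complete flag in an isotropic subspace $U\subset V_i$ of dimension $r$, with $xU=0$ and $v_j\in U^\perp$. It has a proper map $p$ to $E(V)$ and a smooth map $p'$ to the quotient stack of $E(V')$.

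The complex $\mathcal F=p_*p'^*\mathcal P_{L'}$ is the summand of $\bigoplus_\mu\mathbf L_{(i,\dots,i,\mu)}$ cut out by $e_{L'}$. So $\mathcal P_L$ occurs in $\mathcal F$ with total multiplicity $[\Delta_i^rL:L']$. By Proposition 4.1 and condition (b), the total multiplicity of $Z$ in $\mathcal F$ is
$$d\sum_{\varepsilon_i(L)=r,\ D_iL=L'}m(L,Z). \tag{3}$$

We compute it in another way. Take a general point $M\in Z$, lying over $a\in E$. Choose a holomorphic function $g$ near $a$, such that the graph of $dg$ meets $Z$ transversally at $M$. The total multiplicity is the total dimension of the vanishing cycles of $g$ on $\mathcal F$ at $a$. By proper base change, these are the cohomology of $p^{-1}(a)$ with coefficients in the vanishing cycles of $g\circ p$ on $p'^*\mathcal P_{L'}$.

The latter are supported on the variety $\Phi$ of flags $U_\bullet$ in $\mathrm{soc}_iM$. This is a flag bundle over a Lagrangian Grassmannian. It is simply connected, and its total Betti number is $2^br!=d$.

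At these points, $p'^*\mathcal P_{L'}$ is microlocally a shifted constant sheaf of rank $m(L',D_iZ)$ on a submanifold [KS, §6.6]. The points of its singular support that come from covectors on $E$ form a flag bundle over the preimage of $D_iZ$ in $\mathcal I$. By Proposition 5.1, this scheme is smooth along $\Phi$, and by generic smoothness it maps submersively to $Z$ there.

Hence $g\circ p$ is a Morse–Bott function on that submanifold, with critical locus $\Phi$. Its vanishing cycles form a shifted local system of rank $m(L',D_iZ)$ on $\Phi$. So (3) equals $d\cdot m(L',D_iZ)$. ∎

Lemma 6.1 now defines the bijection $Z\mapsto L(Z)$. Together with Proposition 4.1, it proves part (1) of Theorem 3.2.

**8.4. The duality.** We adapt the idea of [EM]. We have $E(V)^*=E(V^t)$. As $q\ne1$, a maximal torus of $G$ has no zero weight on $E$. So the annihilator of the bundle $\widetilde E_\nu$ is the bundle $\widetilde E_{\nu^{-1}}$ for $V^t$, and the Fourier transform sends $\mathbf L_\nu$ to a shift of $\mathbf L_{\nu^{-1}}$.

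The induced isomorphism of convolution algebras fixes the $z_j$ and negates the $t_j$. Compose it with the automorphism that acts by $(-1)^h$ in degree $2h$. We get an automorphism of $\widetilde{\mathcal H}$ that fixes the parameters and inverts the $X_j$. It differs from the Iwahori–Matsumoto involution by an automorphism $\vartheta$ that fixes the ring $B=\bigoplus_\nu\mathbb C[[z,t]]$ pointwise.

We claim that $\vartheta$ is inner. After passing to fractions, we have $\vartheta(w)=a_ww$ for a cocycle $(a_w)$ of $W_n$. For each simple reflection $s$, the automorphism $\vartheta$ preserves $B+B\tau_s$. So $a_s\in B^\times$, and $c_s(1-a_s)\in B$. Since the parameters are variables, $c_s$ has a pole along the fixed locus of $s$. Thus $a_s$ takes the value $1$ at each $\nu$ fixed by $s$, and by conjugation the same holds for all reflections.

The stabilizer $W_\nu$ is generated by reflections. By Shapiro's lemma,
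$$H^1(W_n,B^\times)=H^1(W_\nu,\mathbb C[[z,t]]^\times)=\mathrm{Hom}(W_\nu,\mathbb C^\times).$$
So the cocycle is trivial, which proves the claim.

Therefore the Fourier transform of $\mathcal P_L$ is a shift of $\mathcal P_{\widehat L}$. The Fourier transform preserves microlocal multiplicities under $T^*E\simeq T^*E^*$ [KS, §5.5 and Ch. IX], and this identification sends $Z$ to $Z^t$. Hence $m(\widehat L,Z^t)=m(L,Z)$. The uniqueness in Lemma 6.1 gives part (2). ∎

## 9. Proof in positive characteristic

Let $k_0$ be an algebraic closure of $\mathrm{Frac}\,\mathcal O$, and consider the Hecke algebra over $k_0$ with parameters $[q],[u_1],[u_2]$. The Teichmüller map is an injective homomorphism. So the variety $\Lambda(V)$ and the integers $\kappa,d$ are the same for $k$ and $k_0$.

For $L\in\mathrm{Irr}_k(V)$ and $N\in\mathrm{Irr}_{k_0}(V)$, let $m(L,N)=\dim e_LN$. This is the multiplicity of $L$ in the reduction of $N$.

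Reduction commutes with $\Delta_i^r$. This gives condition (b) of Lemma 6.1. Applied to $\Delta_i^rN=(D_iN)^{\oplus d}$, it gives condition (c), because $d$ is the same over both fields.

**9.1. Lemma.** *The rows of $m$ are linearly independent.*

*Proof.* Let $0\ne c\in K_0$, and take $\mathfrak p$, $\Omega$ and $N$ as in Proposition 7.1. The field $\Omega$ has characteristic zero, and the parameters are multiplicatively independent in it.

Call a weight entry *special* if it, or its inverse, lies in $\pm\mathbf q^{\mathbb Z/2}$ or in some $\mathbf u_j\mathbf q^{\mathbb Z}$. Special entries belong to $A$. By Lusztig's reduction theorem [L1, §8], the other entries are governed by Hecke algebras of type $A$, whose Grothendieck groups are spanned by products of segments [Z]. So we may replace $N$ by a module
$$N(\zeta)=\mathrm{Ind}\big(\delta_1(\zeta_1)\otimes\dots\otimes\delta_h(\zeta_h)\otimes N_0\big)$$
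with the same central character and with $\mathrm{rk}_cN(\zeta)\ne0$. Here $\delta_j(\zeta_j)$ is a one-dimensional module of type $A$ with weight $(\zeta_j,\mathbf q\zeta_j,\dots)$, and $N_0$ is simple with special weights. In particular, $N_0$ is defined over an algebraic closure $\Omega_0$ of $\mathrm{Frac}\,A$.

Each $\zeta_j$ is integral over the complete local domain $\mathcal Z/\mathfrak p$, so it has a residue $\bar\zeta_j\in k^\times$. Substituting $[\bar\zeta_j](1+y_j)$ for $\zeta_j$ gives a family of $\widetilde{\mathcal H}$-modules. It is free over the domain $A[[y_1,\dots,y_h]]\otimes_A\Omega_0$, and $N(\zeta)$ is one of its fibres. The rank of an idempotent is constant in this family. So $\mathrm{rk}_c$ is non-zero on the fibre at $y=0$.

The central character of that fibre is a homomorphism $\mathcal Z\to A$. Modulo $(t_0,t_1,t_2)$, it is the Teichmüller lift of the character $V$. Hence $c$ is non-zero in the group $K_0$ of the completion of $\widetilde{\mathcal H}$ at this lift. So $\mathrm{rk}_c$ is non-zero on some element of $\mathrm{Irr}_{k_0}(V)$. ∎

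Lemma 6.1 gives a bijection $\mathrm{Irr}_k(V)\simeq\mathrm{Irr}_{k_0}(V)$ that preserves the $\varepsilon_i$, commutes with the $D_i$, and makes $m$ unitriangular. Reduction commutes with the Iwahori–Matsumoto involution, so this bijection does too, by uniqueness. Composing it with the bijection of Section 8 completes the proof of Theorem 3.2. ∎

## 10. Applications to classical groups

Let $\rho$ be a self-dual supercuspidal representation of a general linear group, and let $\sigma$ be a supercuspidal representation of some $G_{n_0}$. Let $\mathrm{Irr}_{\rho,\sigma}$ be the set of irreducible complex representations whose supercuspidal support consists of $\sigma$ and unramified twists of $\rho$.

By Heiermann's theorem [He], the corresponding Bernstein blocks are equivalent to the module categories of the algebras $\mathcal H_n$, with
$$q=q_F^{t(\rho)},\qquad u_1=q^{\alpha},\qquad u_2=-q^{\alpha'}.$$
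Here $t(\rho)$ is the torsion number, and $\alpha,\alpha'\geq0$ are the reducibility points over $\sigma$ of $\rho$ and of its other self-dual unramified twist. The twist $\rho|\cdot|^s$ corresponds to $i=q^s$. These equivalences commute with parabolic induction and with Jacquet functors [So]. By (2), they carry Aubert–Zelevinsky duality to $L\mapsto\widehat L$. Theorem 3.2 therefore gives the following result.

**10.1. Theorem.** *There is a bijection $Z\mapsto\pi(Z)$ from $\bigsqcup_V\mathrm{Comp}(V)$ onto $\mathrm{Irr}_{\rho,\sigma}$ such that*
$$\widehat{\pi(Z)}=\pi(Z^t).$$
*For every $s\in\mathbb C$ and $i=q^s$, the highest $\rho|\cdot|^s$-derivative of $\pi(Z)$ has order $\varepsilon_i(Z)$. When this order is positive, the derivative is $2^b$ copies of $\pi(D_iZ)$.*

The Jantzen decomposition [LM, §4.5] reduces the duality for all irreducible representations of $G_n$ to this case and to that of general linear groups. So the three algorithms of [LM] are expressions, in Langlands data, of the single operation $Z\mapsto Z^t$.

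**10.2. Theorem.** *Let $\pi=\pi(Z)$. Let $n_0$ and $n_1$ be the numbers of factors $\rho$ and $\rho|\cdot|^{\pm1}$ in a supercuspidal representation of a Levi subgroup that supports $\pi$. Let $\eta=1$ if $\rho\rtimes\sigma$ is reducible, and $\eta=0$ otherwise. Put*
$$\delta=\eta+n_1-2n_0+\varepsilon_1(Z).$$

1. *If $\delta\le0$, then $\rho\rtimes\pi$ is irreducible.*
2. *If $\delta=1$, then $\rho\rtimes\pi$ is the direct sum of two non-isomorphic irreducible representations.*
3. *If $\delta\geq2$, then $\rho\rtimes\pi$ has an irreducible socle, which occurs in it with multiplicity two.*

*Proof.* Let $L=L(Z)$ and $r=\varepsilon_1(L)$. Let $L'=D_1L$ if $r\geq1$, and $L'=L$ if $r=0$. The integer $f$ attached to $L'$ satisfies $\delta=f-r$. Write $d_r=2^{\max(0,r-f)}r!$.

Let $I=\mathrm{Ind}(1\otimes L)$ be the module corresponding to $\rho\rtimes\pi$. Its socle is isomorphic to its cosocle. Indeed, composing the contragredient with the MVW involution gives an exact contravariant functor that fixes $\rho\rtimes\pi$ and all irreducible representations.

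The module $I$ is a quotient of the module $P$ of 4.2 for $(r+1,L')$. So its constituents with $\varepsilon_1=r+1$ lie over $L'$, and they include all its simple quotients. Counting weights shows that there are $2(r+1)d_r/d_{r+1}$ of them, with multiplicity. This number is $1$ if $\delta\le0$, and $2$ otherwise.

If $\delta\leq0$, the cosocle is simple, occurs once, and is also the socle. So $I$ is simple.

Suppose that $\delta\ge1$. Let $L_1$ be a simple module over $L'$ with $\varepsilon_1=r+1$. Any simple submodule of $\Delta_1^1L_1$ has $\varepsilon_1=r$ and lies over $L'$. It is therefore $L$, because $r<f$. So $L_1$ is a quotient of $I$.

If $\delta=1$, there are two such $L_1$. Each occurs once, both in the socle and in the cosocle, so $I$ is their direct sum.

If $\delta\ge2$, there is one such $L_1$, and it occurs twice. The module $I$ is a quotient of $\mathrm{Ind}(C_{r+1}\otimes L')$, and $\Delta_1^{r+1}L_1=C_{r+1}\otimes L'$. By Frobenius reciprocity, $L_1$ occurs only once in the cosocle. ∎

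For $\mathrm{Sp}_{2n}(F)$, the Iwahori–Hecke algebra is $\mathcal H_n$ with $(q,u_1,u_2)=(q_F,q_F,-1)$. For $\mathrm{SO}_{2n+1}(F)$, it is $\mathcal H_n$ with $(q,u_1,u_2)=(q_F,q_F^{1/2},-q_F^{1/2})$. In any characteristic prime to $q_F$, its simple modules correspond to the irreducible representations with non-zero Iwahori-fixed vectors [Vi]. This gives the next statement.

**10.3. Corollary.** *Let $\ell$ be a prime not dividing $2q_F(q_F-1)$. The irreducible $\overline{\mathbb F}_\ell$-representations of $G_n$ with non-zero Iwahori-fixed vectors are classified by the sets $\mathrm{Comp}(V)$, where $V$ has dimension $2n$ and is graded by $\overline{\mathbb F}_\ell^{\times}$. The Iwahori–Matsumoto involution acts on them by $Z\mapsto Z^t$.*

We end with a combinatorial form of the classification, the analogue of aperiodicity for $\mathrm{GL}_n$. Suppose that $q$ has finite order $e\geq2$. Let $\Gamma$ be a coset of $q^{\mathbb Z}$ that is stable under inversion and contains neither $u_1$ nor $u_2$. A *segment* is a sequence $(i,qi,\dots,q^{l-1}i)$ in $\Gamma$, and its dual is obtained by inverting and reversing it. A multisegment is *symmetric* if it equals its dual and its self-dual segments have even multiplicity.

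**10.4. Proposition.** *The simple modules with weights in $\Gamma$ are classified by the symmetric multisegments such that, for every $l\geq1$, at least one of the $e$ segments of length $l$ has multiplicity at most $1$.*

*Proof.* Symmetric multisegments index the $G$-orbits of nilpotent $x$, and $\Lambda(V)$ lies in the union of the conormal bundles of these orbits. By Proposition 5.1, its components are the closures of the conormal bundles that it contains. These correspond to the $x$ for which every self-adjoint $y$ of degree $q^{-1}$ commuting with $x$ is nilpotent.

Write $V=\bigoplus_lM_l\otimes\mathbb C[x]/(x^l)$. Each multiplicity space $M_l$ is symplectic, and it is graded by the $e$ segments of length $l$. The operator $y$ induces on each $M_l$ a self-adjoint operator that shifts the grading cyclically. All such operators occur, and $y$ is nilpotent exactly when they all are.

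The multiplicity of a non-zero eigenvalue of such an operator is even, because the operator is self-adjoint on a symplectic space. It is also bounded by the dimension of each graded piece. So the operator is nilpotent if some piece has dimension at most $1$.

Conversely, suppose that all pieces have dimension at least $2$. Then $M_l$ has a non-degenerate graded subspace whose pieces all have dimension $2$, and this subspace carries an invertible self-adjoint shift. ∎
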